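# Abstract Riemann–Hilbert correspondences and the Hamiltonian structure of equations of Painlevé type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study biholomorphic maps from a smooth quasi-projective variety $M$ onto an affine variety $Y$ which grow like the monodromy map of a moduli space of connections. No linear equation, moduli problem or invariant tensor is assumed. We prove that $\dim M$ is even and that the boundary divisor of $M$ is nef of numerical dimension $\frac12\dim M$. We also prove that each Kähler class at infinity of $M$ gives a nonzero closed 2-form, regular on $M$ and logarithmic on $Y$. As a consequence, a primitive algebraic differential equation of any order which is solved by such a correspondence is a Hamiltonian system for an algebraic symplectic form.

## 1. Introduction

### 1.1. The purpose

Inaba, Iwasaki and Saito [IIS] derived the Painlevé property of the Painlevé VI and Garnier equations from one geometric fact. For generic exponents, the monodromy map is a biholomorphism from the phase space onto an affine variety. These phase spaces have further special features.

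- Their dimension is even.
- They carry an algebraic symplectic form for which the equations are Hamiltonian.
- Their boundary is numerically degenerate. For surfaces this is the Okamoto–Painlevé condition [Ok], [STT]. In higher dimension it reflects the Hitchin fibration [Hi], whose base has half the dimension.

These features are usually obtained from the linear equation or by explicit calculation. One of the questions posed in [IIS] concerns the geometric meaning of the symplectic structure. We take up its converse form:

> Are these features already forced by the existence of a Riemann–Hilbert correspondence?

We show that the first and the third always are, and that the second is forced for primitive equations.

### 1.2. The framework

Varieties are complex and irreducible. A *completion* of a smooth variety is a smooth projective compactification with simple normal crossing boundary.

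Let $M$ be smooth and quasi-projective of dimension $N\ge1$, with a completion $X=M\cup D$. Let $P$ be an effective divisor with support $D$ and canonical section $s_P$, and let $\rho>0$. Using a smooth metric, set
$$r=\|s_P\|^{-\rho}\ge1 .$$

**Definition 1.1.** Let $Y\subset\mathbf C^q$ be a smooth affine variety. A biholomorphism $F:M\to Y$ is an *abstract Riemann–Hilbert correspondence* if, for some $(X,P,\rho)$,
$$\frac{\log\log\|F\|}{\log r}\longrightarrow1\qquad(r\to\infty).\tag{1}$$

Condition (1) holds in particular when $\log\|F\|\asymp r$ near infinity. This is the case for Serre's biholomorphism between the universal vector extension of an elliptic curve and $(\mathbf C^*)^2$ [Har]. It is also the case for the correspondence of [IIS] with generic exponents (Proposition 7.1).

We identify $M$ and $Y$ as complex manifolds. A closed subvariety, or a possibly singular foliation, is *bi-algebraic* if it is algebraic for both structures. The weight filtration $W$ on $H^2$ always refers to $Y$.

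### 1.3. Main results

Let $F:M\to Y$ be an abstract Riemann–Hilbert correspondence.

#### 1.3.1. The dimension and the boundary divisor

**Theorem 1.1** (Cf. Proposition 3.1 and §6.1).

1. *The dimension $N=2n$ is even.*
2. *The divisor $P$ is nef of numerical dimension $n$.*
3. *Every bi-algebraic subvariety has even dimension.*

For $N=2$, assertion (2) gives $P\cdot D_i=0$ for every component $D_i$ of $D$, as for an Okamoto–Painlevé pair.

#### 1.3.2. The symplectic structure

**Theorem 1.2** (Cf. §6.2). *Let $c\in H^2(M,\mathbf R)$ be the restriction of a Kähler class of $X$.*

1. *We have $c\notin W_3H^2(Y)$.*
2. *There is a nonzero closed 2-form $\omega$, regular on $M$ and logarithmic on $Y$, with $[\omega]\equiv c \pmod{W_3}$.*
3. *Either $\omega$ is nondegenerate at every point, or its kernel is a bi-algebraic foliation of rank strictly between $0$ and $N$.*
4. *The form $\omega$ is symplectic if $N=2$, if $b_2(M)=1$, or if $W_3H^2(Y)=0$.*

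Thus no affine variety of odd dimension is a monodromy manifold in the sense of Definition 1.1. The same holds for $\mathbf C^N$ and for the complement of a smooth ample divisor.

### 1.4. The Hamiltonian system

Let $T\subset\mathbf C^s$ be Zariski open, and let $\pi:\mathcal M\to T$ be a smooth quasi-projective family with connected fibers $M_t$ of dimension $N$. An *algebraic differential system of order $N$* is a set of commuting regular vector fields $v_1,\dots,v_s$ on $\mathcal M$ lifting the $\partial/\partial t_i$.

We say that the system is *solved by a Riemann–Hilbert correspondence* if, over some ball $\Delta\subset T$, there is a holomorphic map $F:\pi^{-1}(\Delta)\to Y$ such that

- $F$ is constant along solutions;
- each $F_t:M_t\to Y$ satisfies Definition 1.1.

We call the system *primitive* if there is no ball in $T$ over which the flows preserve a holomorphic family of algebraic foliations of the $M_t$ of rank strictly between $0$ and $N$.

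**Theorem 1.3** (Cf. §6.3). *Consider a system solved by a Riemann–Hilbert correspondence.*

1. *Its order is even. Over $\Delta$ it preserves a nonzero closed 2-form which is algebraic on every $M_t$.*
2. *Assume that it is primitive. Then, after replacing $T$ by a finite étale covering of a Zariski open subset, there is an algebraic closed 2-form $\Omega$ on $\mathcal M$ which is symplectic on the fibers and satisfies $\iota_{v_i}\Omega=0$.*

In canonical coordinates $\Omega=\sum dp_k\wedge dq_k-\sum dH_i\wedge dt_i$, and $\iota_{v_i}\Omega=0$ is Hamilton's system.

The scope of these results is as follows. We assume the correspondence and do not derive it from the Painlevé property. We treat biholomorphisms, and not the contractions which occur in [IIS] for special exponents. We do not know whether the second alternative in Theorem 1.2 (3) ever occurs.

### 1.5. Related works

For moduli of connections and representations, symplectic forms were constructed by Goldman [Go], Iwasaki [Iw], Boalch [Bo] and in [IIS]. All these constructions use the trace pairing of the linear problem.

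Hausel and Rodriguez-Villegas [HRV] showed that the polarization class has type $(2,2)$ on twisted character varieties. De Cataldo, Hausel and Migliorini [dCHM] found a similar exchange of weights on Hilbert schemes and asked for a general setting. Theorem 1.2 (1) shows that weight four is a consequence of growth alone.

Ueda [Ue] classified the compactifications of $(\mathbf C^*)^2$. Simpson [S3] proved exponential estimates for monodromy along general lines of connections.

The idea of relating the growth of a divisor on an affine variety to the Hodge type of its class goes back to Cornalba and Griffiths [CG]. Our main estimate, Theorem 5.1, is of this kind. Its proof uses both algebraic structures, together with bend-and-break. It bounds the numerical dimension of $P$ from above by $N/2$. The opposite inequality comes from the topology of Stein spaces.

## 2. Cells and plurisubharmonic functions

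We put $d^c=\sqrt{-1}(\bar\partial-\partial)$ and abbreviate "plurisubharmonic" to "psh". We write $f\lesssim g$ if $f\le Cg$ for a constant $C$. We write $f\preccurlyeq g^a$ if $f\lesssim g^{a+\varepsilon}$ for every $\varepsilon>0$. The letters $A,C$ denote large constants which may change. Fix a Kähler form $\theta$ on $X$, with class $c$ on $M$.

### 2.1. Functions on $Y$

Choose a completion $\overline Y=Y\cup\bigcup E_i$ carrying an ample divisor $\sum a_iE_i$ with all $a_i\ge1$. It is obtained by resolving the projective closure of $Y$.

Let $\sigma_i$ define $E_i$. Choose metrics such that $x_i=-\log\|\sigma_i\|^2\ge1$ and such that, with
$$\psi=\sum a_ix_i,\qquad \theta_Y=dd^c\psi,\qquad \Lambda=\sum dx_i\wedge d^cx_i,$$
the form $\theta_Y$ is Kähler on $\overline Y$. Since $\psi\asymp\log(e+\|F\|)$, condition (1) says that
$$\psi\preccurlyeq r,\qquad r\preccurlyeq\psi .$$

For $1<b\le2$ put $\Psi_b=A\psi^b+\sum x_i^b$. The forms $dd^cx_i$ are smooth on $\overline Y$ and $x_i\le\psi$. Hence, for large $A$,
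$$0\le\Psi_b\lesssim\psi^b,\qquad dd^c\Psi_b\gtrsim\psi^{b-2}\Lambda+\psi^{b-1}\theta_Y.\tag{2}$$

**Lemma 2.1.** *Let $Z\subset Y$ be algebraic of dimension $p$. Let $g_1,\dots,g_p$ be smooth psh functions on $\{\psi<4R\}$ with $|g_i|\le B_i$. Then*
$$\int_{Z\cap\{\psi\le R\}}dd^cg_1\wedge\dots\wedge dd^cg_p\le C_Z\prod_i\frac{B_i}{R}.$$

*Proof.* Put $h=2(\psi/R-2)$. The function $\max(g_i/B_i,h)$ equals $g_i/B_i$ near $\{\psi\le R\}$ and equals $h$ for $\psi\ge3R$. So it extends by $h$ to a psh function on $Y$. By Stokes' theorem, the mixed Monge–Ampère mass [BT] of these functions on $Z$ is $(2/R)^p\int_Z\theta_Y^p$. ∎

### 2.2. Cells

Let $V$ be $M$ or $Y$. Cover its completion by the unit polydiscs of finitely many charts $\{|z_i|<100\}$ in which the boundary is $z_1\cdots z_d=0$. For $k=1,2,3$ and $t\in[0,\infty)^d$ put
$$Q_k=\{2^{-k}<|\zeta_i|<2^k\ (i\le d),\ \ |\zeta_i|<2^k\ (i>d)\},$$
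$$\iota_t(\zeta)=(e^{-t_1}\zeta_1,\dots,e^{-t_d}\zeta_d,\zeta_{d+1},\dots,\zeta_N).$$
We call $\iota_t$ a *$V$-cell* and identify $Q_k$ with its image. For integral $t$, the sets $Q_1$ cover $V$. These cells have bounded overlaps, and their coordinate changes have uniformly bounded derivatives.

Norms, masses and derivatives on a cell refer to $\zeta$ and to its Euclidean Kähler form $\beta$. We use the following properties.

- On an $M$-cell, $r$ varies by a bounded factor, $|t|\lesssim1+\log r$, and $r^{-C}\beta\lesssim\theta\lesssim\beta$.
- On a $Y$-cell, each $x_i$ has bounded oscillation, $|t|\lesssim\psi$, and $\beta\asymp\theta_Y+\Lambda$.

For a smooth function $g$, let $m_g(t)$ be the mean of $g\circ\iota_t$ over $Q_2$.

**Lemma 2.2.** *The following hold uniformly on cells, for smooth real functions.*

1. *If $g$ is psh, the mass of $dd^cg$ on $Q_2$ is $\lesssim\sup_{Q_3}|g|$.*
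2. *If $g$ is psh on $V$, then $m_g$ is convex, and its Hessian is $\lesssim$ the mass of $dd^cg$ on $Q_2$.*
3. *If $-S\beta\le dd^cg\le dd^c\Phi+S\beta$ for a constant $S$, then*
$$\sup_{Q_1}|g|\lesssim\|g\|_{L^1(Q_2)}+\sup_{Q_2}|\Phi|+S.$$
4. *There is $\delta>0$ such that $\int_{Q_1}e^{-\delta g}\le C$ for all psh $g$ with $\|g\|_{L^1(Q_2)}\le1$.*

*Proof.* Assertion (1) follows by integration against a cutoff function. For (2), the function $m_g$ is psh in complex $t$ and independent of $\operatorname{Im}t$, and the bound follows by differentiating under the integral. For (3), apply the submean inequality to $g+CS|\zeta|^2$ and to $\Phi-g+CS|\zeta|^2$. Assertion (4) follows from [Hö, Theorem 4.4.5] by a covering argument. ∎

**Lemma 2.3.** *Let $w\ge1$ vary by a bounded factor on $V$-cells. Let $\Theta$ be a smooth closed positive $(1,1)$-form on $V$ whose mass on each $Q_1$ is $\lesssim w$. Then*
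$$\Theta=\Theta^\natural+dd^cg,$$
*where $g\le0$ is smooth, $\|g\|_{L^1(Q_2)}\lesssim w$, and $\Theta^\natural$ and each of its derivatives are $\lesssim w$ on cells.*

*Proof.* Cover $V$ with bounded overlaps by balls of a fixed small radius in cell coordinates. Take a partition of unity $\chi_j$ with bounded derivatives, supported in the concentric balls of half the radius.

On each ball write $\Theta=dd^cg_j$ with $g_j\le0$ and $\|g_j\|_{L^1}\lesssim w$. Put $g=\sum\chi_jg_j$. Locally,
$$\Theta-dd^cg=dd^c\sum_j\chi_j(g_k-g_j).$$
The functions $g_k-g_j$ are pluriharmonic, so their interior derivatives are bounded by their $L^1$ norms. ∎

## 3. The boundary divisor

### 3.1. Nefness and a singular volume form

**Proposition 3.1.** *The divisor $P$ is nef.*

*Proof.* Suppose that $P\cdot\Gamma<0$ for a curve $\Gamma$. Then $\Gamma\subset D$. Resolve a surface containing $\Gamma$ and meeting $M$. We obtain $f:S\to X$ and a smooth curve $G\subset S$ mapping onto $\Gamma$. Let $a>0$ be the multiplicity of $G$ in $f^*P$.

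For small $\delta>0$, the divisor $P'=f^*P-\delta G$ is effective, has the same support as $f^*P$, and satisfies $P'\cdot G<0$. Choose a metric on $P'$ with negative curvature along $G$, and put
$$\ell=-\log\|s_{P'}\|-A\|s_G\|^2=\rho^{-1}\log r+\delta\log\|s_G\|+O(1).$$
This is an exhaustion of $f^{-1}(M)$. For large $A$, the form $dd^c\ell$ is negative definite on a neighborhood $U$ of $G$.

Let $p_R$ minimize $\ell$ on $\{\psi\ge R\}$. By approaching a general point of $G$, we see that
$$\ell(p_R)\le(1-\delta/a+o(1))\,\rho^{-1}\log R.$$
On the other hand $\log r(p_R)\ge(1-o(1))\log R$. Hence $\|s_G(p_R)\|\to0$, and $p_R\in U$ for large $R$.

Take a small nonconstant disc centered at $p_R$ in the zero set of the Levi polynomial of $\ell$. Off its center we have $\ell<\ell(p_R)$, and therefore $\psi<R$. Since $\psi(p_R)\ge R$, this contradicts the maximum principle. ∎

**Proposition 3.2.** *There are a measure $\mu$ on $M$ and $\delta>0$ with the following properties.*

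1. *The density of $\mu$ in every holomorphic chart of $M$ is psh.*
2. *We have $\mu\lesssim r^C\theta^N$.*
3. *We have $\int_B\theta^N\lesssim\mu(B)^\delta$ for every Borel set $B\subset M$.*

*Proof.* We claim that $K_X+2NP$ is pseudo-effective. Otherwise, by [BDPP], it is negative on an irreducible curve $\Gamma$ in a covering family. Thus $\Gamma$ meets $M$, and $-K_X\cdot\Gamma>2N\,P\cdot\Gamma\ge0$.

Since $P$ is nef, bend-and-break [Ko, Theorem II.5.8] gives a rational curve $L$ through a point of $\Gamma\cap M$ with
$$P\cdot L\le2N\,\frac{P\cdot\Gamma}{-K_X\cdot\Gamma}<1.$$
Then $P\cdot L=0$, so $L$ is a compact curve in the Stein manifold $M$. This proves the claim.

Take a singular metric on $K_X+2NP$ with local psh weights $\varphi$, and let $f_P$ be a local equation of $P$. The measures $e^\varphi|f_P|^{-4N}|dz|^2$ glue to a measure $\mu$ on $M$ satisfying (1) and (2). A small negative power of $e^\varphi$ is locally integrable on $X$, so (3) follows from Hölder's inequality. ∎

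### 3.2. The numerical dimension

In this subsection $Z\subset M$ is an algebraic subvariety of dimension $p\ge1$, with closure $\overline Z\subset X$. Put
$$k=\nu(Z)=\max\{j:P^j\cdot\theta^{p-j}\cdot\overline Z>0\}.$$
Thus $\nu(M)$ is the numerical dimension of $P$.

**Proposition 3.3.** *The class $c^{p-k}$ is nonzero on $Z$, and $k\ge p/2$.*

*Proof.* We may assume that $k<p$. Let $\widetilde Z\to\overline Z$ be a projective resolution on which the preimage $\widetilde D$ of $D$ has simple normal crossings. Let $H$ be ample on $\widetilde Z$.

The class $\theta$ is nef and big on $\widetilde Z$, so
$$0\le P^{k+1}H^{p-k-1}\lesssim P^{k+1}\theta^{p-k-1}=0.$$
Hence $P^kH^{p-k-1}\widetilde D_i=0$ for every component $\widetilde D_i$. On $\widetilde D_i$, the classes $(P+\varepsilon H)^k$ are therefore represented by positive forms whose mass tends to zero. It follows that $P^k$ vanishes in $H^{2k}(\widetilde D_i,\mathbf R)$.

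By [D3, Proposition 8.2.7], a class on $\widetilde Z$ which vanishes on every $\widetilde D_i$ vanishes on $\widetilde D$. So $P^k$ comes from $H^{2k}_c(\widetilde Z\setminus\widetilde D)$. Since $P^k\theta^{p-k}>0$, the class $c^{p-k}$ is nonzero on $\widetilde Z\setminus\widetilde D$, and hence on $Z$.

A Stein space of dimension $p$ has no cohomology above degree $p$ [Ham]. Thus $2(p-k)\le p$. ∎

**Proposition 3.4.** *For every $\varepsilon>0$ and large $R$,*
$$\int_{Z\cap\{\psi\le R\}}\theta_Y^k\wedge\theta^{p-k}\ge R^{k-\varepsilon}.$$

*Proof.* First let $p=k$. Then $P$ is big on $\overline Z$, so there is a dominant morphism $f:Z\to\mathbf C^k$. Take a resolution of $\overline Z$ on which $f$ extends to a morphism to $\mathbf P^k$. Choose a prime divisor dominating the hyperplane at infinity. It lies over $D$.

On a small neighborhood $U$ of a general point of this divisor, $\|f\|\asymp r^a$ for some $a>0$. Moreover $f(U)$ contains all points of large norm in an open cone. Put
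$$g=\log^+(\|f\|/R^a),\qquad h=R^{\varepsilon-1}\psi-R^{2\varepsilon}.$$

The measure $(dd^cg)^k$ is the pullback of a multiple of the invariant probability measure on the sphere of radius $R^a$. Its mass on $U\cap\{\|f\|=R^a\}$ is therefore bounded below independently of $R$. On this set $r\asymp R$, so $h<0\le g$ for large $R$.

Since $g\lesssim\log(e\psi)$, the set $\{h<g\}$ is contained in $\{\psi\le2R^{1+\varepsilon}\}$. The comparison principle [BT] gives
$$1\lesssim\int_{\{h<g\}}(dd^cg)^k\le\int_{\{h<g\}}(dd^ch)^k\le R^{(\varepsilon-1)k}\int_{Z\cap\{\psi\le2R^{1+\varepsilon}\}}\theta_Y^k.$$
As $\varepsilon$ is arbitrary, the assertion follows in this case.

In general we may replace $\theta$ by a Fubini–Study form. By Crofton's formula, the integral is a constant times the average of the corresponding integrals over the linear sections of $Z$ of dimension $k$. The first case applies to a general section. Fatou's lemma completes the proof. ∎

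## 4. Construction of a potential

### 4.1. Logarithmic forms and a first bound

**Proposition 4.1.** *Every holomorphic 2-form $\omega$ on $Y$ with logarithmic poles on $\overline Y$ is algebraic on $M$.*

*Proof.* Locally $\omega$ is a combination of products of logarithmic 1-forms with bounded coefficients. By (2), on an $M$-cell,
$$\omega\wedge\bar\omega\wedge\beta^{N-2}\lesssim(dd^c\Psi_2)^2\wedge\beta^{N-2}.$$
By the Chern–Levine–Nirenberg inequality, the integral over $Q_2$ is $\lesssim\sup_{Q_3}\Psi_2^2\lesssim r^C$. The coefficients of $\omega$ thus have polynomial growth along $D$, and $\omega$ is meromorphic on $X$. ∎

We recall the following facts from [D2].

- The space $F^2H^2(Y)$ is the space of logarithmic 2-forms, and these forms are closed.
- The space $W_2H^2(Y)$ is the image of $H^2(\overline Y)$.
- The quotient $\mathrm{Gr}^W_3$ has types $(2,1)$ and $(1,2)$.
- The quotient $\mathrm{Gr}^W_4=H^2/W_3$ has type $(2,2)$ and is detected by the double residues along the $E_i\cap E_j$.

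**Lemma 4.2.** *The mass of $\theta$ on $Q_1$ in a $Y$-cell is $\lesssim\psi^C$.*

*Proof.* By the facts above, $c=[\theta_1+\omega_0+\bar\omega_0]$. Here $\omega_0$ is logarithmic and $\theta_1$ is a smooth closed real $(1,1)$-form on $\overline Y$. Adding a multiple of the exact form $\theta_Y$, we may assume that $0\le\theta_1\le A\,dd^c\psi$.

The mass of $\theta_1$ on $M$-cells is then $\lesssim r^2$. Lemma 2.3 on $M$ gives $\theta_1=\theta_1^\natural+dd^cg_1$. Lemma 2.2 (3) gives $|g_1|\lesssim r^2$.

Call a form on $M$ *tempered* if all its derivatives have polynomial growth along $D$. Tempered forms compute $H^*(M)$. Indeed, they form fine sheaves on $X$, and the homotopy operator retracting a punctured polydisc onto a torus preserves temperedness. By Proposition 4.1 we can therefore write
$$\theta-\theta_1^\natural-\omega_0-\bar\omega_0=d\alpha$$
with $\alpha$ real and tempered. Taking $(1,1)$-parts, we obtain
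$$\theta\le(d\alpha)^{1,1}+dd^cg,\qquad g=A\psi-g_1,\qquad|g|+|\alpha|_\theta\lesssim\psi^C.$$

Now work on a $Y$-cell. Let $\chi$ be a fixed cutoff function on $Q_2$, equal to $1$ on $Q_1$, and put $I=\int\chi^2\theta\wedge\beta^{N-1}$. Note that $|\alpha|_\beta\lesssim|\alpha|_\theta(\operatorname{tr}_\beta\theta)^{1/2}$. Stokes' theorem and the Cauchy–Schwarz inequality give $I\lesssim\psi^C(\sqrt I+1)$, which proves the lemma. ∎

### 4.2. A representative of the Kähler class

From now on we put
$$b=\begin{cases}3/2&\text{if }c\in W_3H^2(Y),\\ 2&\text{otherwise.}\end{cases}\tag{3}$$

A form on $Y$ has *logarithmic growth* if each of its derivatives on $Y$-cells is bounded by a power of $\psi$. Burgos, Kramer and Kühn [BKK] proved that the inclusion of the holomorphic logarithmic de Rham complex into the complex of such forms is a filtered quasi-isomorphism for the Hodge filtration.

This has the following local consequence. Near a point of $\overline Y$, an exact real $(1,1)$-form of logarithmic growth equals $d\alpha$ with $\alpha$ real of logarithmic growth. Moreover $\alpha^{0,1}=\bar\partial f$ with $f$ of logarithmic growth. So the form equals $dd^c\operatorname{Im}f$.

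**Proposition 4.3.** *We can write $\theta=\eta+dd^cu$, where $u$ is smooth, $u\le C\psi^C$, and $\pm\eta\lesssim dd^c\Psi_b$.*

*Proof.* By Lemmas 4.2 and 2.3, $\theta=\theta^\natural+dd^cg$ with $g\le0$ and $\theta^\natural$ of logarithmic growth. It suffices to treat $\theta^\natural$.

For real pluriharmonic functions $f,h$ put
$$\langle f,h\rangle=df\wedge dh+d^cf\wedge d^ch.$$
This is a closed real $(1,1)$-form. For holomorphic $H$ we have
$$\langle f,\operatorname{Re}H\rangle=-dd^c(f\operatorname{Im}H).\tag{4}$$

In a boundary chart put $\xi_i=-\log|z_i|^2$. The forms $\langle\xi_i,\xi_j\rangle$ with $i<j\le d$ give a basis of $H^2$ of the punctured polydisc. So on a finite covering $\{U_a\}$ of $\overline Y$ we have
$$\theta^\natural=\eta_a+dd^cu_a,\qquad\eta_a=\sum_{i<j}C^a_{ij}\langle\xi_i,\xi_j\rangle,$$
with real constants $C^a_{ij}$ and functions $u_a$ of logarithmic growth.

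Let $\mathcal E$ be the sheaf of functions $f_0+\sum f_ix_i$ with all $f_i$ smooth on $\overline Y$. We claim that $u_a-u_{a'}\in\mathcal E$. Near a point of $U_a\cap U_{a'}$, formula (4) shows that $\eta_a-\eta_{a'}$ is a combination of the local basis forms modulo $dd^c\mathcal E$. This combination vanishes because $\eta_a-\eta_{a'}$ is exact. So $u_a-u_{a'}$ is, modulo $\mathcal E$, pluriharmonic of logarithmic growth. By Laurent expansion, such a function is a linear combination of the $\xi_i$ plus a function pluriharmonic across the boundary. This proves the claim.

Take a smooth partition of unity $\chi_a$ on $\overline Y$. Put $u_0=\sum\chi_au_a$ and $\eta=\theta^\natural-dd^cu_0$. Locally $\eta\in\eta_a+dd^c\mathcal E$, so
$$\pm\eta\lesssim\Lambda+\psi\theta_Y.$$
By (2), this settles the case $b=2$.

Suppose now that $c\in W_3$. Then all $C^a_{ij}$ vanish, so the coefficients of the $x_i$ in $u_a-u_{a'}$ are locally constant. Write $u_a-u_0=f_{a,0}+\sum f_{a,i}x_i$. The forms $d^c(f_{a,i}|_{E_i})$ glue to a global form on $E_i$. The $dd^c$-lemma on $E_i$ gives a function $G_i$ with $dd^cG_i=dd^c(f_{a,i}|_{E_i})$. Extend $G_i$ smoothly to $\overline Y$, and replace $u_0$ by $u_0+\sum G_ix_i$.

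The new $\eta$ is locally the sum of a smooth form and forms $dd^c(fx_i)$ with $dd^c(f|_{E_i})=0$. Every term of $dd^cf$ then contains one of $z_i,\bar z_i,dz_i,d\bar z_i$ as a factor, and $x_i|z_i|$ is bounded. Evaluating on a tangent vector, we find
$$|\eta|\lesssim\theta_Y+\sqrt{\Lambda\,\theta_Y}\lesssim\psi^{-1/2}\Lambda+\psi^{1/2}\theta_Y.$$
By (2), this is the assertion for $b=3/2$. ∎

## 5. The growth of the potential

**Theorem 5.1.** *There is a smooth function $v$ on $M$ with $dd^cv\ge\theta$ and $|v|\preccurlyeq\psi^b$.*

*Proof.* Put $v=u+A\Psi_b$, with $u$ as in Proposition 4.3. For large $A$,
$$\theta\le dd^cv\le\theta+2A\,dd^c\Psi_b,\qquad v\le C\psi^C.\tag{5}$$
The structure of $M$ will show that $v$ can be large only if it is also very negative on a sizable set. The structure of $Y$ will exclude this.

*Step 1. Estimates on $M$-cells.* By (5) and Lemma 2.2 (1), the mass of $dd^cv$ on $Q_2$ is $\preccurlyeq r^b$. Integrating the Hessian of $m_v$ along the segment from $0$ to $t$, we obtain $|m_v(t)|\preccurlyeq r^b$.

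Let $v^\pm$ be the positive and negative parts of $v$, so that $|v|=2v^\pm\mp v$. Lemma 2.2 (3) gives, for either sign and every $\varepsilon>0$,
$$\sup_{Q_1}|v|\lesssim r^{b+\varepsilon}+\|v^\pm\|_{L^1(Q_2)}.\tag{6}$$
With the plus sign, (5) and (6) show that $|v|\lesssim\psi^C$. So the number
$$\kappa=\inf\{a\ge b:|v|\lesssim\psi^a\}$$
is finite, and $|v|\preccurlyeq\psi^\kappa$. Put
$$\Sigma=\{v<-\psi^{\kappa-1/4}\}.$$

*Step 2. Estimates on $Y$-cells.* Fix a $Y$-cell. Put $R=\sup_{Q_3}\psi$ and $B=\sup_{\{\psi<4R\}}|v|$, so that $B\preccurlyeq R^\kappa$. Let $\tau_i$ be the value of $x_i$ at a point of the cell, and put
$$h=A\psi+\sum\log(1+e^{x_i-\tau_i}).$$
For $A$ large and independent of the cell, $h$ is psh on $Y$ and $dd^ch\gtrsim\theta_Y+\Lambda$ on $Q_2$. Also $|h|\lesssim R$ on $\{\psi<4R\}$.

On $\{\psi<4R\}$ we have $dd^c(v+B)^2\ge2\,dv\wedge d^cv$. Lemma 2.1, applied to $(v+B)^2,h,\dots,h$, gives
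$$\int_{Q_2}|\nabla v|^2\lesssim B^2/R.$$
By Poincaré's inequality,
$$\|v-m_v(t)\|_{L^1(Q_2)}\preccurlyeq R^{\kappa-1/2}.$$

The function $m_v$ is convex, so $m_v(t)\ge-C(1+|t|)\ge-CR$. Since $\kappa-\frac14>1$, we have $m_v(t)-v\gtrsim R^{\kappa-1/4}$ on $\Sigma\cap Q_1$ for large $R$. By Lemma 2.2 (4), the Lebesgue measure of $\Sigma\cap Q_1$ is $\lesssim\exp(-R^{1/5})$.

*Step 3. Return to $M$.* Let $\mu$ be as in Proposition 3.2. Its density on a $Y$-cell is psh. On $Q_1$ this density is therefore $\lesssim\mu(Q_2)\lesssim R^C$.

The number of cells with integral $t$ which meet $\{\psi\le R\}$ grows polynomially in $R$. Summing the estimate of Step 2, we obtain
$$\mu(\Sigma\cap\{\psi\ge R\})\lesssim\exp(-R^{1/6}).$$
By Proposition 3.2 (3), the $\theta^N$-volume of this set decreases faster than any power of $R$.

On an $M$-cell we have $\beta\lesssim r^C\theta$ and $\psi\gtrsim r^{1/2}$. So the Lebesgue measure of $\Sigma\cap Q_2$ is $O(r^{-a})$ for every $a$. Since $|v|\lesssim r^C$ on $\Sigma$ and $v^-\le\psi^{\kappa-1/4}$ off $\Sigma$, we get
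$$\|v^-\|_{L^1(Q_2)}\preccurlyeq r^{\kappa-1/4}.$$
Now (6) with the minus sign gives $\kappa\le\max(b,\kappa-\frac14)$. Hence $\kappa=b$. ∎

## 6. Proofs of the main results

### 6.1. Proof of Theorem 1.1

Let $Z$ be bi-algebraic of dimension $p\ge1$, and let $k=\nu(Z)$. By Theorem 5.1 and Lemma 2.1,
$$\int_{Z\cap\{\psi\le R\}}\theta_Y^k\wedge\theta^{p-k}\le\int_{Z\cap\{\psi\le R\}}(dd^c\psi)^k\wedge(dd^cv)^{p-k}\preccurlyeq R^{(b-1)(p-k)}.$$
Together with Propositions 3.3 and 3.4, this gives
$$\boxed{\,p-k\le k\le(b-1)(p-k).\,}\tag{7}$$
Since $b\le2$, we have $p=2k$. This proves (3). Taking $Z=M$ and using Proposition 3.1, we obtain (1) and (2). ∎

### 6.2. Proof of Theorem 1.2

For $Z=M$, inequality (7) is impossible with $b=3/2$. By (3), this means that $c\notin W_3$.

The space $F^2$ maps onto $H^2/W_3$. So there is a logarithmic form $\omega$ with $[\omega]\equiv c\pmod{W_3}$. It is closed and nonzero, and it is algebraic on $M$ by Proposition 4.1. This proves (1) and (2).

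If $\omega^n=0$, the kernel of $\omega$ is a bi-algebraic foliation of rank strictly between $0$ and $N$. If $\omega^n\ne0$, each component of its zero divisor is bi-algebraic of odd dimension $N-1$. By Theorem 1.1 (3) there is no such component. This proves (3).

For $N=2$ we have $\omega^n=\omega\ne0$. If $W_3=0$, then $[\omega^n]=c^n$, which is nonzero by Proposition 3.3. Finally, if $b_2=1$, then $W_3=0$ by (1). This proves (4). ∎

### 6.3. Proof of Theorem 1.3

Apply Theorems 1.1 and 1.2 to one fiber. The order is even, and we obtain a logarithmic form $\omega$ on $Y$ with $[\omega]\ne0$. Put $\Omega=F^*\omega$. It is closed and satisfies $\iota_{v_i}\Omega=0$. Its restriction $\omega_t$ to every $M_t$ is algebraic by Proposition 4.1. This proves (1).

Assume that the system is primitive. The kernels of the $\omega_t$ are preserved by the flows, so $\omega$ is symplectic by Theorem 1.2 (3). It remains to show that $\omega_t$ depends algebraically on $t$. We shrink $T$ and $\Delta$ freely.

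Choose a relative completion of $\mathcal M$. Let $\mathcal V_j$ be the sheaf on $T$ of closed relative 2-forms with poles of order at most $j$ along the boundary. By Baire's theorem, $(\omega_t)$ is a holomorphic section of some $\mathcal V_j$ over a smaller ball.

The Lie derivatives along the $v_i$ define an algebraic flat connection on $\bigcup_j\mathcal V_j$. The sections of $\mathcal V_j$ all of whose derivatives remain in $\mathcal V_j$ form an algebraic vector bundle $\mathcal W$ with flat connection. The family $(\omega_t)$ is a flat section of $\mathcal W$.

We claim that $\mathcal W$ has rank one. A regular function on $M_t$ is a holomorphic function on $Y$ bounded by a power of $\psi$, so it is constant. Let $(\omega'_t)$ be another flat section. The characteristic polynomial of $\omega_t^{-1}\omega'_t$ is constant on $M_t$, and by invariance it is independent of $t$. If $a$ is a root, then $\omega'_t-a\omega_t$ is closed, invariant and everywhere degenerate. By primitivity it vanishes. This proves the claim.

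Since $[\omega]\ne0$, taking cohomology classes embeds $\mathcal W$ in the Gauss–Manin connection on $H^2(M_t)$. So $\mathcal W$ has regular singularities. Its local system embeds in a weight graded piece, which is a polarizable variation of Hodge structure with an integral lattice. A rank one local subsystem of such a variation has finite monodromy [D2, Corollaire 4.2.8].

Thus $(\omega_t)$ is algebraic on a finite étale covering of $T$. The form $\Omega$ is determined by $(\omega_t)$ and the equations $\iota_{v_i}\Omega=0$, so it is algebraic as well. ∎

## 7. The case of parabolic connections

We check that the correspondence of [IIS] satisfies Definition 1.1. This section is not used in the proofs above.

Let $M$ be the moduli space of rank two parabolic connections on $\mathbf P^1$ with at least four poles and generic exponents $\boldsymbol\lambda$. Let $Y$ be the corresponding moduli space of $SL_2(\mathbf C)$-representations, embedded by trace functions. By [IIS, Theorem 7.1], the map $F=\mathbf{RH}$ is a biholomorphism.

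We use Simpson's compactification by $\hbar$-connections [S1, §11]. For the parabolic setting see [S2], [LSS] and [Yo]. It is the quotient by $\mathbf C^*$ of the moduli space of stable parabolic $\hbar$-connections with exponents $\hbar\boldsymbol\lambda$, with the nilpotent Higgs bundles removed.

Let $X$ be a completion dominating it. Choose $P$ and $\rho$ so that $\rho P$ is the pullback of the $\mathbf Q$-divisor $\hbar=0$. Every sequence $\nabla_j$ tending to infinity in $M$ then has a subsequence for which
$$\hbar_j\nabla_j\longrightarrow\Phi,\qquad r(\nabla_j)\asymp|\hbar_j|^{-1}.$$
Here $\Phi$ is a trace free Higgs field with nilpotent residues, and $q=-\det\Phi\ne0$.

**Proposition 7.1.** *We have $\log\|F\|\asymp r$ near infinity.*

*Proof.* The upper bound is Gronwall's inequality along finitely many loops.

If the lower bound fails, there is a sequence as above with $|\hbar_j|\log\|F(\nabla_j)\|\to0$. The least norm of a tuple of monodromy matrices representing a point of $Y$ is a locally bounded semialgebraic function. So it is polynomially bounded. We may therefore choose fundamental solutions $S_j$ whose monodromy matrices have norm $\exp(o(1/|\hbar_j|))$.

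On the universal covering of the punctured line, put
$$u_j=|\hbar_j|\bigl(\log\|S_j\|-\log\|S_j(z_0)\|\bigr),$$
using convergent smooth bundle metrics. These functions are locally uniformly Lipschitz. A subsequence converges to a subharmonic function $u$. By the choice of $S_j$, the function $u$ is single valued on the punctured line.

We may assume that $\arg\hbar_j\to\alpha$. Near a point where $q\ne0$, the local WKB solutions give
$$u=\max(c_++\operatorname{Re}\phi,\ c_--\operatorname{Re}\phi),\qquad\phi=e^{-\sqrt{-1}\alpha}\int\sqrt q,$$
where one of the constants $c_\pm$ may be $-\infty$. Hence $|du|=|\sqrt q|$ almost everywhere.

The poles of $q$ are at most simple, so $u$ is bounded near the punctures. It therefore extends to a subharmonic function on $\mathbf P^1$ and is constant. This contradicts $q\ne0$. ∎

## 8. List of notation

| Notation | Meaning | Place |
|---|---|---|
| $X,D,P,r$ | completion of $M$, boundary, growth function | §1.2 |
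| $\theta,c$ | Kähler form on $X$ and its class on $M$ | §2 |
| $x_i,\psi,\theta_Y,\Lambda,\Psi_b$ | functions and forms on $Y$ | §2.1 |
| $Q_k,\beta,m_g$ | cells, Euclidean form, mean value | §2.2 |
| $\mu$ | volume form with psh density | Proposition 3.2 |
| $\nu(Z)$ | numerical dimension of $P$ on $\overline Z$ | §3.2 |
| $b$ | growth exponent | (3) |
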